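\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}

\newcommand{\Set}[2]{\{{#1}\mid{#2}\}}
\newcommand{\seq}[2]{\langle{#1}\mid{#2}\rangle}
\newcommand{\HH}[1]{\mathrm{H}_{#1}}
\newcommand{\POT}[1]{\mathcal{P}({#1})}
\newcommand{\uhr}{{\upharpoonright}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\mo}{\mathfrak{o}}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\lh}{lh}
\DeclareMathOperator{\crit}{crit}
\DeclareMathOperator{\Ult}{Ult}
\DeclareMathOperator{\col}{Col}

\title[Definable clubs and the second uniform indiscernible]{On Definable Closed Unbounded Sets and the Second Uniform Indiscernible}
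\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Under Martin's Maximum, the closed unbounded filter on $\omega_1$ is generated by sets that are constructible from reals, and consequently the second uniform indiscernible $u_2$ equals $\omega_2$. We prove that if every real has a sharp and $u_2=\omega_2$, then there is an inner model with a Woodin cardinal. Steel and Welch had obtained a strong cardinal from this hypothesis, which is consistent relative to a Woodin cardinal with a measurable cardinal above it. The main step shows that, below a Woodin cardinal, a single mouse of cardinality $\aleph_1$ bounds all countable mice in the mouse order. Its proof doubles an iteration tree over an elementary submodel.
\end{abstract}

\maketitle

\section{Introduction}\label{section:Intro}

How much of the closed unbounded filter is generated by simply definable sets? Ben-Neria and L\"ucke \cite{BL} study this question for $\Sigma_1$-definitions and exhibit many cardinals at which the definable closed unbounded sets are scarce. At the opposite extreme lies one of their two motivating examples: by results of Woodin, Martin's Maximum implies that the filter on $\omega_1$ is generated by sets that are $\Sigma_1$-definable from $\omega_1$ and a real. This paper concerns the large cardinals needed for the principles behind that example.

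\begin{definition}\label{definition:Basic}\leavevmode
\begin{enumerate}
\item A subset of $\omega_1$ is \emph{$\mathbf{\Sigma}_1$-stationary} \cite{BL} if it meets every closed unbounded $C\subseteq\omega_1$ such that $\{C\}$ is $\Sigma_1$-definable from parameters in $\HH{\omega_1}\cup\{\omega_1\}$.
\item \emph{Admissible club guessing} states that every real has a sharp and every closed unbounded subset of $\omega_1$ contains one that is constructible from a real.\footnote{See \cite[Theorem 3.19]{W} for the equivalent formulation that explains the name.}
\item If every real has a sharp, then $u_2=\sup\Set{(\omega_1^V)^{+L[x]}}{x\in\mathbb{R}}$.
\end{enumerate}
\end{definition}

The ordinal $u_2$ is the second uniform indiscernible. It equals $\boldsymbol{\delta}^1_2$, the supremum of the lengths of the $\mathbf{\Delta}^1_2$-prewellorderings of the reals, and it is at most $\omega_2$. The equation $u_2=\omega_2$ is therefore an effective failure of the Continuum Hypothesis. It follows from admissible club guessing.

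Steel and Van Wesep \cite{SVW} forced $u_2=\omega_2$ over a model of determinacy. Woodin derived admissible club guessing from the saturation of the non-stationary ideal on $\omega_1$ and a measurable cardinal \cite[Theorems 3.16 and 3.17]{W}. By a theorem of Shelah, it can thus be forced from a Woodin cardinal with a measurable cardinal above it. In the other direction, Steel and Welch \cite{SW} showed that $u_2=\omega_2$ yields an inner model with a strong cardinal. The question whether a Woodin cardinal is necessary goes back to their work (see also \cite[\S7]{CMIP}), and to our knowledge their bound has not been improved. We answer this question.

\begin{theorem}\label{theorem:Main}
If every real has a sharp and $u_2=\omega_2$, then every real belongs to an inner model with a Woodin cardinal.
\end{theorem}

The sharps matter here: without them, an inaccessible cardinal suffices for $\boldsymbol{\delta}^1_2=\omega_2$, even with $\omega_1$ inaccessible to reals \cite{FW}. We also prove the following results.

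\begin{itemize}
\item If there is no inner model with a Woodin cardinal, then some mouse of cardinality at most $\aleph_1$ bounds all countable mice in the mouse order (Theorem \ref{theorem:Bound}). No sharps are assumed.
\item Admissible club guessing yields an inner model with a Woodin cardinal. Given a normal precipitous ideal on $\omega_1$ and a measurable cardinal, so does the statement that all $\mathbf{\Sigma}_1$-stationary subsets of $\omega_1$ are stationary (Theorem \ref{theorem:Clubs}).
\item If there is a measurable cardinal and $\boldsymbol{\delta}^1_2=\omega_2$, then all $\mathbf{\Delta}^1_2$ games are determined (Corollary \ref{corollary:Determinacy}).
\end{itemize}

Woodin cardinals have been obtained from presaturated ideals and related hypotheses by restricting a generic embedding to the core model $K$ (see \cite[\S7]{CMIP} and \cite{CS}). The equation $u_2=\omega_2$ supplies no such embedding, so we construct a substitute. Given an iteration tree on a countable mouse and an elementary submodel $X$, we build a new tree in which each interval of the old tree that $X$ misses is run twice in succession. This gives two embeddings of the old last model into the new one that agree on $X$. If every mouse of cardinality $\aleph_1$ is below a countable mouse, then these pairs of embeddings produce extenders witnessing that a countable ordinal is a Shelah cardinal in $K$.

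Section \ref{section:Prelim} lists the facts about mice and $K$ that we use. Section \ref{section:Doubles} contains the doubling construction, and Section \ref{section:Bound} uses it to bound the countable mice. Section \ref{section:Length} relates the mouse order to $u_2$, following Steel. The consistency strength results are derived in Section \ref{section:Strength}, and Section \ref{section:Problems} lists some open problems.

\section{Preliminaries about mice and the core model}\label{section:Prelim}

\emph{In Sections \ref{section:Prelim}--\ref{section:Length}, we assume that there is no inner model with a Woodin cardinal.} Premice and normal (that is, maximal) iteration trees are as in \cite{FSIT} and \cite{Outline}. All models of an iteration tree are well-founded. We write $M|\alpha$ for the initial segment of $M$ of height $\alpha$ without its top extender. We use the word \emph{mouse} in the following narrow sense.

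\begin{definition}\label{definition:Mouse}
A \emph{mouse} is a passive, fully iterable premouse that satisfies $\mathrm{ZFC}^-$, has a largest cardinal and has no Woodin cardinals.
\end{definition}

Our assumption implies that mice are $1$-small. Each cofinal well-founded branch of a normal tree $\calT$ on a mouse has a $Q$-structure, which is a level of $L(\mathcal{M}(\calT))$ and determines the branch. This gives the following standard facts (see \cite[\S\S2 and 7]{CMIP} and \cite[\S6]{Outline}).

\begin{fact}\label{fact:Mice}\leavevmode
\begin{enumerate}
\item\label{item:Unique} A normal tree of limit length on a mouse has exactly one cofinal well-founded branch. Hence every normal tree on a mouse follows its iteration strategy.
\item Elementary substructures of mice collapse to mice, and proper initial segments of normal iterates of mice are iterable.
\item\label{item:Absolute} Being a mouse is absolute between $V$ and its inner models. Moreover, let $H$ be a transitive model of a sufficiently large fragment of $\mathrm{ZFC}$ and of our standing assumption. Then every iterable phalanx of mice that belongs to $H$ is iterable in $H$.
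\end{enumerate}
\end{fact}

For mice $M$ and $N$, we write $M<^*N$ if, in their coiteration, the main branch on the $M$-side does not drop and its last model is a proper initial segment of the last model on the $N$-side. We write $M\leq^*N$ if $N<^*M$ fails. By the Dodd--Jensen Lemma, $\leq^*$ is a prewellordering, the \emph{mouse order} (see \cite[\S7]{CMIP}). The coiteration has cardinality at most $|M|+|N|$. By Fact \ref{fact:Mice}\eqref{item:Unique}, transitive models that contain it recognize it correctly. We let $\mo$ denote the order type of the mouse order on the countable mice.

Let $K$ be the core model of Jensen and Steel. We use two of its properties.

\begin{fact}[{\cite[Theorem 1.1]{JS}}]\label{fact:Covering}
The class $K$ is an iterable proper class premouse, and $(\lambda^+)^K=\lambda^+$ for every singular cardinal $\lambda$.
\end{fact}

\begin{fact}[Steel]\label{fact:Maximal}
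There is a mouse $W$ with $W|\omega_2=K|\omega_2$ that has the following property. Let $\xi<\omega_1$ and let $F$ be a $(\xi,\omega_1)$-extender over $W$. Assume that $\Ult(W,F)|\omega_1=W|\omega_1$ and that the phalanx $\langle W,\Ult(W,F),\omega_1\rangle$ is iterable. Then $F\uhr\nu\in W$ for all $\nu<\omega_1$.
\end{fact}

This is the usual criterion for absorbing an extender into $K$; see \cite[Theorem 8.6]{CMIP} and its treatment in \cite{CZ}. These sources work below a measurable cardinal, and \cite{JS} provides the required theory of thick hulls without one. We recall the argument. Take $W$ to be a stable universal weasel in the sense of \cite{JS} that witnesses the soundness of $K|\omega_2$. If its height is the successor of a suitable singular cardinal, then $W$ has a largest cardinal and is a mouse. Compare $W$ with the phalanx. By universality and the hull and definability properties, both sides reach a common model $Q$ without dropping, and $Q$ lies above $\Ult(W,F)$. Moreover, the two resulting embeddings of $W$ into $Q$ agree on $\POT{\xi}^W$. Hence $F$ is an initial segment of the first extender on the branch from $W$ to $Q$, and the initial segment condition gives the conclusion.

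\section{Doubles of mice}\label{section:Doubles}

\subsection{Reflecting ultrafilters}

Fix an uncountable regular cardinal $\chi$ and $X\prec\HH{\chi}$. We use the following version of the model-theoretic notion of a coheir.

\begin{definition}
An ultrafilter $D$ on the set of finite partial functions from $\HH{\chi}$ to $X$ is \emph{$X$-reflecting} if, whenever $\varphi$ is a formula with parameters in $X$ and $\HH{\chi}\models\varphi(u_0,\ldots,u_n)$, we have $\HH{\chi}\models\varphi(r(u_0),\ldots,r(u_n))$ for $D$-almost all $r$.
\end{definition}

\begin{lemma}\label{lemma:Reflecting}
There is an $X$-reflecting ultrafilter. Moreover, suppose that $\xi<\kappa$ are ordinals, $\kappa\in X$, and $E\subseteq X\cap\kappa$ meets every $T\in X$ with $\xi\in T$. Then there is an $X$-reflecting $D$ such that $r(\xi)\in E$ for $D$-almost all $r$.
\end{lemma}

\begin{proof}
The required sets have the finite intersection property because $X\prec\HH{\chi}$. For the second part, suppose that $\varphi(\xi,\vec{u})$ holds in $\HH{\chi}$. The set $T$ of all $\eta<\kappa$ with $\HH{\chi}\models\exists\vec{v}\,\varphi(\eta,\vec{v})$ belongs to $X$ and contains $\xi$. So there is $\eta\in T\cap E$, and witnesses $\vec{v}$ for $\eta$ can be found in $X$.
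\end{proof}

Given an $X$-reflecting $D$, let $H^*$ be the ultrapower of $\HH{\chi}$ by $D$, which may be ill-founded. There are two elementary embeddings $d,h:\HH{\chi}\to H^*$, namely
$$d(u)=[r\mapsto u]_D\qquad\text{and}\qquad h(u)=[r\mapsto r(u)]_D,$$
and they agree on $X$.

Let $\theta\in X$ be an ordinal. For $\beta\in\theta\setminus X$, set $\beta^{\downarrow}=\sup(X\cap\beta)$ and $\beta^{\uparrow}=\min(X\setminus\beta)$. Both are limit ordinals, and $\beta^{\downarrow}\notin X$. For each $\gamma\in X\cap\beta$, almost all $r$ satisfy $\gamma<r(\beta)<\beta^{\uparrow}$, and then $r(\beta)<\beta^{\downarrow}$ since $r(\beta)\in X$. Therefore
\begin{equation}\label{equation:Order}
d(\alpha)<h(\beta)\ \text{ if }\alpha<\beta^{\downarrow},\qquad h(\beta)<d(\alpha)\ \text{ if }\alpha\geq\beta^{\downarrow}.
\end{equation}
So $d[\theta+1]\cup h[\theta+1]$ arises from $\theta+1$ by replacing each gap $[\beta^{\downarrow},\beta^{\uparrow})$ of $X$ with two consecutive copies, the $h$-copy coming first. This is a well-order. Together with the two maps into it, it is determined up to isomorphism by $\theta$ and $X\cap\theta$.

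\begin{definition}
Let $M\in X$ be a mouse. For an $X$-reflecting $D$, let $M_D\prec d(M)$ consist of the points that are definable in $d(M)$, by standard formulas, from elements of $d[M]\cup h[M]$. A \emph{double of $M$ over $X$} is a triple $\langle M^+,d^+,h^+\rangle$ such that $M^+$ is a mouse and, for \emph{every} $X$-reflecting $D$, there is an isomorphism $\sigma:M^+\to M_D$ with $\sigma\circ d^+=d\uhr M$ and $\sigma\circ h^+=h\uhr M$.
\end{definition}

\begin{lemma}\label{lemma:Base}
Let $N\in X$ be a mouse.
\begin{enumerate}
\item If $N$ is countable, then $\langle N,\mathrm{id},\mathrm{id}\rangle$ is a double of $N$ over $X$.
\item If $N\in L[a]$, where $a$ is a set of ordinals with $\sup(a)\subseteq X$ and $a,a^\#\in X$, then $N$ has a double over $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first part holds because $N\subseteq X$. For the second, pick a limit $\gamma\in X$ of Silver indiscernibles for $L[a]$ with $N\in L_\gamma[a]$. Let $J\in X$ be the set of indiscernibles below $\gamma$. Then $d[J]\cup h[J]$ is a well-ordered subset of $d(J)$ without a largest element. Hence the hull of $d[J]\cup h[J]\cup d[\sup(a)]$ in $d(L_\gamma[a])$ is the Ehrenfeucht--Mostowski model that $a^\#$ assigns to this well-order. It is isomorphic to some $L_{\gamma'}[a]\prec L[a]$.

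This hull contains $d[L_\gamma[a]]\cup h[L_\gamma[a]]$. By \eqref{equation:Order}, the ordinal $\gamma'$ and the two induced embeddings of $L_\gamma[a]$ into $L_{\gamma'}[a]$ do not depend on $D$. Both send $N$ to the same $N'$, which is a mouse by Fact \ref{fact:Mice}\eqref{item:Absolute}. The hull in $N'$ of the two pointwise images of $N$ collapses to the desired double.
\end{proof}

\subsection{Doubling an iteration tree}

The next theorem is our main tool. Its proof is a variation of the copying construction, related to the tree embeddings of \cite{Stacks}.

\begin{theorem}\label{theorem:Double}
Let $M<^*N$ be mice in $X$, and let $\theta+1$ be the length of the tree on $N$ in their coiteration. If $N$ has a double over $X$, then so does $M$. Moreover, the double of $M$ is determined by $M$, $N$, the double of $N$ and the set $X\cap\theta$.
\end{theorem}

\begin{proof}
Let $\calU\in X$ be the tree on $N$, without padding. Denote its models, extenders and tree order by $N_\alpha$, $E_\alpha$ and $<_U$. Fix an $X$-reflecting $D$. In $H^*$, the object $\calU^*=d(\calU)=h(\calU)$ is a normal tree, for which we write $N^*_s$, $E^*_s$ and $<_{U^*}$. Set $I=d[\theta+1]\cup h[\theta+1]$. Below, $g$ always stands for one of $d$ and $h$. For $\alpha<\theta$, the successor of $g(\alpha)$ in $I$ is $g(\alpha+1)$. So $g(\alpha)$ is a limit point of $I$ exactly when $\alpha$ is a limit ordinal.

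\begin{claim*}
Let $s\in I$, and let $\lambda\leq\theta$ be a limit ordinal such that $g[\lambda]$ is a cofinal subset of $\Set{t\in I}{t<s}$. Then $g(\beta)<_{U^*}s$ for all $\beta<_U\lambda$.
\end{claim*}

\begin{proof}[Proof of the Claim]
If $s\in\ran(g)$, then $s=g(\lambda)$ and we are done. Otherwise, $s$ is the image of some $\alpha\notin X$ under the other embedding. By \eqref{equation:Order} and the cofinality assumption, $s$ is the first point of its copy of a gap, that is, $\alpha=\alpha^{\downarrow}$. The branch $[0,\alpha^{\uparrow})_U$ belongs to $X$ and is closed unbounded in $\alpha^{\uparrow}$. Hence its intersection with $X$ is cofinal in $\alpha$, and so $\alpha<_U\alpha^{\uparrow}$.

If $g=d$, then $s=h(\alpha)$ and $\lambda=\alpha$. Given $\beta<_U\alpha$, pick $\gamma\in X$ with $\beta<_U\gamma<_U\alpha$. Then $d(\beta)<_{U^*}d(\gamma)=h(\gamma)<_{U^*}s$.

If $g=h$, then $s=d(\alpha)$ and $\lambda=\alpha^{\uparrow}\in X$. Given $\beta<_U\lambda$, both $h(\beta)$ and $s$ lie on the branch below $h(\lambda)=d(\lambda)$. Since $h(\beta)<s$, we get $h(\beta)<_{U^*}s$.
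\end{proof}

Let $N^+$ be the mouse in the double of $N$. We construct a normal tree $\calU^+$ on $N^+$, indexed by the well-order $I$, with models $N^+_s$ and extenders $E^+_s$. We also construct maps $\sigma_s:N^+_s\to N^*_s$, maintaining the following statements.
\begin{enumerate}[label=(\alph*)]
\item\label{item:a} The tree order, drops and degrees of $\calU^+$ are those of $\calU^*$ restricted to $I$.
\item\label{item:b} The map $\sigma_s$ is a near $\deg(s)$-embedding, and $g[N_\alpha]\subseteq\ran(\sigma_s)$ whenever $s=g(\alpha)$.\footnote{As usual, an embedding of a type III premouse is defined on its squash and extended through the ultrapower by the top extender. Our maps send the natural length $\nu$ of that extender to its counterpart in the target. The image is not smaller, by $\Sigma_1$-elementarity. It is not larger, because the range contains a pair representing the counterpart.}
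\item\label{item:c} If $t<s$, then $\sigma_t(E^+_t)=E^*_t$. The map $\sigma_s$ agrees with $\sigma_t$ below $\lh(E^+_t)$, and it sends $\nu(E^+_t)$ and $\lh(E^+_t)$ to $\nu(E^*_t)$ and $\lh(E^*_t)$.
\item\label{item:d} The maps $\sigma_s$ commute with the branch embeddings of $\calU^+$ and $\calU^*$.
\end{enumerate}
Note that the drops of $\calU^*$ on the branch to $g(\alpha)$ are the images of the finitely many drops of $\calU$ on $[0,\alpha]_U$, so they all lie in $I$. The map $\sigma_0:N^+\to N_D\prec d(N)$ is given by the double of $N$.

\smallskip

\emph{Successor steps.} Let $s=g(\alpha)$ with $\alpha<\theta$. Let $\beta$ be the $U$-predecessor of $\alpha+1$, let $t=g(\beta)$, and write $N_{\alpha+1}=\Ult_n(P,E_\alpha)$ with $P\trianglelefteq N_\beta$. By \ref{item:b}, the extender $E^*_s=g(E_\alpha)$ has a preimage $E^+_s$ under $\sigma_s$, and $g(P)$ has a preimage $P^+\trianglelefteq N^+_t$ under $\sigma_t$. Here top extenders correspond to top extenders, and whole models to whole models.

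By \ref{item:c} and the normality of $\calU^*$, the extender $E^+_s$ is longer than all earlier extenders of $\calU^+$, and $t$ is the least $u\in I$ with $\crit(E^+_s)<\nu(E^+_u)$. The map $\sigma_t$ is a near embedding that agrees with $\sigma_s$ below $\lh(E^+_t)$. Hence $P^+$ and $n$ are the model and the degree prescribed for $E^+_s$ by the rules for normal trees. We set $N^+_{s+1}=\Ult_n(P^+,E^+_s)$, which is well-founded because $N^+$ is a mouse. The Shift Lemma \cite[Lemma 5.2]{FSIT} provides the map
$$\sigma_{s+1}\bigl([a,f]_{E^+_s}\bigr)=[\sigma_s(a),\sigma_t(f)]_{E^*_s}$$
and gives \ref{item:c} and \ref{item:d}. For $n>0$, the expression $\sigma_t(f)$ means that $\sigma_t$ is applied to the parameter defining $f$. Since $g([a,f]_{E_\alpha})=[g(a),g(f)]_{E^*_s}$, the range of $\sigma_{s+1}$ contains $g[N_{\alpha+1}]$.

The map $\sigma_{s+1}$ is a near embedding by the argument of \cite[Lemma 1.3]{Tame}. That argument shows inductively that each measure of $E^+_s$ and the corresponding measure of $E^*_s$ have the same $\Sigma_1$-definition over $P^+$ and $g(P)$, in parameters that correspond under $\sigma_t$. The ill-foundedness of $H^*$ is harmless here and in the Shift Lemma. The induction runs along $\calU^+$, and it uses only \ref{item:a}--\ref{item:d} and first-order properties of $\calU^*$, such as \L o\'s's Theorem and the elementarity of branch embeddings.

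\smallskip

\emph{Limit steps.} Let $s$ be a limit point of $I$, and let $c$ be the cofinal well-founded branch of the tree constructed so far. We show that
\begin{equation}\label{equation:Branch}
c=\Set{t\in I}{t<_{U^*}s}.
\end{equation}
Choose $g$ such that $c\cap\ran(g)$ is cofinal in $c$, and set $b=g^{-1}[c]$ and $\lambda=\sup(b)$. By \ref{item:a}, the set $b$ is a cofinal branch of $\calU\uhr\lambda$ with finitely many drops. By \ref{item:b} and \ref{item:d}, the maps $\sigma_{g(\beta)}^{-1}\circ g$, for large $\beta\in b$, embed the direct limit along $b$ into the direct limit along $c$. So $b$ is well-founded, and $b=[0,\lambda)_U$ by Fact \ref{fact:Mice}\eqref{item:Unique}. The claim now shows that every element of $c$ is $<_{U^*}$-below $s$. Since $c$ is cofinal and downward closed, \eqref{equation:Branch} follows.

Let $N^+_s$ be the direct limit along $c$. By \eqref{equation:Branch}, there is a unique map $\sigma_s$ satisfying \ref{item:d}. It is a near embedding and satisfies \ref{item:c}, as in any copying construction. Suppose that $s=g'(\alpha)$ with $g'\in\{d,h\}$. Every element of $N_\alpha$ comes from some $N_\beta$ with $\beta<_U\alpha$, and $g'(\beta)\in c$. This gives the rest of \ref{item:b} and completes the construction.

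\smallskip

\emph{Independence of $D$.} Set $e^g_\alpha=\sigma^{-1}_{g(\alpha)}\circ g:N_\alpha\to N^+_{g(\alpha)}$. The maps $e^g_0$ are given by the double of $N$. In the notation of the successor step, we have
$$E^+_{g(\alpha)}=e^g_\alpha(E_\alpha)\qquad\text{and}\qquad e^g_{\alpha+1}([a,f])=[e^g_\alpha(a),e^g_\beta(f)].$$
At limit stages, $\calU^+$ follows its unique well-founded branch, and $e^g_\alpha$ is determined by commutativity. This recursion refers only to $\calU$, the double of $N$ and the order described in \eqref{equation:Order}. Hence $\calU^+$ and the maps $e^g_\alpha$ depend only on the data listed in the theorem.

Finally, let $k:M\to Q$ be the embedding on the $M$-side of the coiteration. Then $k,Q\in X$, and $Q$ is a proper initial segment of $N_\theta$. Set $Q^+=e^d_\theta(Q)=e^h_\theta(Q)$. This is a proper initial segment of the last model of $\calU^+$, and $\sigma_{d(\theta)}$ embeds it elementarily into $d(Q)$. So $Q^+$ is a mouse. Let $Y\prec Q^+$ be the hull of the ranges of $e^d_\theta\circ k$ and $e^h_\theta\circ k$. Then $\sigma_{d(\theta)}[Y]$ is the image of $M_D$ under the elementary map $d(k)=h(k)$. Hence the collapse of $Y$, with the two induced embeddings of $M$, is a double of $M$ over $X$.
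\end{proof}

\subsection{A partition property}

Doubles do not depend on the ultrafilter, and this yields a form of ineffability. The sequence in the next lemma need not belong to $M$. The use of the lexicographic order comes from Kunen's characterization of ineffable cardinals.

\begin{lemma}\label{lemma:Ineffable}
Let $\kappa<\chi$ be uncountable regular cardinals, let $M\in\HH{\chi}$ be a mouse and let $p\in\HH{\chi}$. Assume that $M$ has a double over every $X\prec\HH{\chi}$ with $|X|<\kappa$, $X\cap\kappa\in\kappa$ and $M,p\in X$. Let $S\subseteq\kappa$ be stationary, and let $b_\xi\in M\cap\POT{\xi}$ for $\xi\in S$. Then there is $B\subseteq\kappa$ such that $B\cap\xi=b_\xi$ for stationarily many $\xi\in S$.
\end{lemma}

\begin{proof}
Let $\seq{X_\xi}{\xi<\kappa}$ be a continuous increasing chain of such submodels that contain $\kappa$ and $\seq{b_\xi}{\xi\in S}$ and whose union includes $\kappa$. Consider a limit ordinal $\xi\in S$ with $X_\xi\cap\kappa=\xi$. For every $X_\xi$-reflecting $D$, the function $r\mapsto b_{r(\xi)}$ represents $h(b_\xi)$. Since $M$ has a double over $X_\xi$, the truth value of $h(b_\xi)\leq_{\mathrm{lex}}d(b_\xi)$ does not depend on $D$. By Lemma \ref{lemma:Reflecting}, one of the sets
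$$\Set{\eta\in S\cap\xi}{b_\eta\leq_{\mathrm{lex}}b_\xi}\qquad\text{and}\qquad\Set{\eta\in S\cap\xi}{b_\eta>_{\mathrm{lex}}b_\xi}$$
is therefore disjoint from some $T_\xi\in X_\xi$ with $\xi\in T_\xi$.

By Fodor's Lemma, both $T_\xi$ and the alternative that occurs are constant on a stationary set $S'\subseteq S$. Then $\seq{b_\xi}{\xi\in S'}$ is lexicographically monotone. By induction on $\alpha<\kappa$, the sequence $\seq{b_\xi\cap\alpha}{\xi\in S'}$ is constant from some index $f(\alpha)<\kappa$ on. Let $B$ be the union of the eventual values. Then $B\cap\xi=b_\xi$ for all $\xi\in S'$ that are closed under $f$.
\end{proof}

\section{A bound for the countable mice}\label{section:Bound}

Mitchell, Schimmerling and Steel \cite{Max} showed that $K|\omega_2$ is universal for countable mice. We show that a smaller mouse suffices.

\begin{theorem}\label{theorem:Bound}
There is a mouse $M$ of cardinality at most $\aleph_1$ such that $N\leq^*M$ for every countable mouse $N$.
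\end{theorem}

\begin{proof}
Assume, towards a contradiction, that every mouse of cardinality at most $\aleph_1$ is $<^*$-below a countable mouse. We apply Section \ref{section:Doubles} with $\chi=\omega_2$. Observe that if $X\prec\HH{\omega_2}$ is countable, $\xi=X\cap\omega_1$ and $B\in X\cap\POT{\omega_1}$, then every $X$-reflecting ultrafilter satisfies
\begin{equation}\label{equation:Trace}
B=\Set{\alpha<\omega_1}{h(\alpha)\in d(B\cap\xi)}.
\end{equation}
Indeed, for almost all $r$, we have $r(\alpha)<\xi$, and $r(\alpha)\in B$ if and only if $\alpha\in B$. Let $W$ be given by Fact \ref{fact:Maximal}.

\begin{claim*}
There are a sequence $\vec{B}=\seq{B_\gamma}{\gamma<\omega_1}$ of subsets of $\omega_1$ and a closed unbounded $C\subseteq\omega_1$ such that $K\cap\POT{\xi}\subseteq\Set{B_\gamma\cap\xi}{\gamma<\xi}$ for all $\xi\in C$.
\end{claim*}

\begin{proof}[Proof of the Claim]
By collapsing a hull of $W$, we find a mouse $M_0$ of cardinality $\aleph_1$ with $M_0|\omega_1=K|\omega_1$. By acceptability, $M_0$ and $K$ have the same bounded subsets of $\omega_1$. Pick a countable mouse $N_0$ with $M_0<^*N_0$, and let $\theta<\omega_2$ be as in Theorem \ref{theorem:Double}. Let $\vec{Z}=\seq{Z_\xi}{\xi<\omega_1}$ be a continuous chain of countable sets with union $\theta$.

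By Lemma \ref{lemma:Base} and Theorem \ref{theorem:Double}, the mouse $M_0$ has a double over every countable $X\prec\HH{\omega_2}$ with $M_0,N_0\in X$, and this double depends only on $X\cap\theta$. Hence at most $\aleph_1$ doubles $\langle M^+,d^+,h^+\rangle$ arise from models $X$ such that $X\cap\theta$ occurs in $\vec{Z}$. Let $\vec{B}$ enumerate the sets $\Set{\alpha<\omega_1}{h^+(\alpha)\in d^+(b)}$ given by these doubles and by the elements $b$ of $M_0$.

If $\vec{B}$ is not as desired, then for all $\xi$ in a stationary set $S$, we can pick $b_\xi\in K\cap\POT{\xi}$ outside $\Set{B_\gamma\cap\xi}{\gamma<\xi}$. Lemma \ref{lemma:Ineffable} yields $B\subseteq\omega_1$ such that $S'=\Set{\xi\in S}{B\cap\xi=b_\xi}$ is stationary. Choose a countable $X\prec\HH{\omega_2}$ containing $M_0$, $N_0$, $\vec{Z}$ and $B$, with $\xi=X\cap\omega_1\in S'$. Then $X\cap\theta=Z_\xi$ and $B\cap\xi\in M_0$. So \eqref{equation:Trace} shows that $B=B_\gamma$ for some $\gamma<\omega_1$. This contradicts the choice of $b_\zeta$ for any $\zeta\in S'$ above $\gamma$.
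\end{proof}

Let $V_\Theta$ be a sufficiently elementary rank initial segment of $V$. Take $Y\prec V_\Theta$ of cardinality $\aleph_1$ with $\omega_1\cup\{W,\vec{B}\}\subseteq Y$. Let $H$ be its transitive collapse and let $M$ be the image of $W$. Then $M$ is a mouse, $M|\omega_1=K|\omega_1$ and $\vec{B}\in H$. In $H$, the mouse $M$ has the property stated in Fact \ref{fact:Maximal}.

Pick a countable mouse $N$ with $M<^*N$ and a countable $X\prec\HH{\omega_2}$ containing $M$, $N$, $\vec{B}$ and $C$. Then $\xi=X\cap\omega_1$ lies in $C$, and $M$ has a double $\langle M^+,d^+,h^+\rangle$ over $X$. Fix an $X$-reflecting $D$. Since $h(\alpha)<d(\xi)$ for all $\alpha<\omega_1$, we can define
$$A=\Set{d(f)(h(a))}{n<\omega,\ a\in[\omega_1]^n,\ f\in M\text{ is a function on }[\xi]^n}.$$
Then $d[M]\subseteq A\subseteq M_D$. Moreover, $A\prec M_D$, because $M$ satisfies $\mathrm{ZFC}^-$ and has definable Skolem functions.

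\begin{claim*}
The elements of $A$ that belong to $d(K|\xi)$ are exactly those of $h[K|\omega_1]$.
\end{claim*}

\begin{proof}[Proof of the Claim]
Let $e\in X$ be the canonical enumeration of $K|\omega_1$ in order type $\omega_1$. Then $e\uhr\xi\in M$ enumerates $K|\xi=X\cap(K|\omega_1)$. For $\alpha<\omega_1$, we have $h(e(\alpha))=d(e\uhr\xi)(h(\alpha))$, which gives one inclusion.

Conversely, let $f:[\xi]^n\to K|\xi$ be in $M$. Then $f\subseteq K|\xi$ and $e^{-1}[f]\in K\cap\POT{\xi}$. So $e^{-1}[f]=B_\gamma\cap\xi$ for some $\gamma<\xi$. The set $\tilde{f}=e[B_\gamma]$ belongs to $X$ and satisfies $\tilde{f}\cap X=f$. By elementarity, it is a function from $[\omega_1]^n$ to $K|\omega_1$. Given $a\in[\omega_1]^n$, almost all $r$ satisfy
$$f(r(a))=\tilde{f}(r(a))=r(\tilde{f}(a)).$$
Hence $d(f)(h(a))=h(\tilde{f}(a))$.
\end{proof}

Let $\pi:A\to M'$ be the transitive collapse, and set $i=\pi\circ d:M\to M'$. By the last claim, $\pi(h(u))=u$ for all $u\in K|\omega_1$. It follows that
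$$\crit(i)=\xi,\qquad i(\xi)=\omega_1\qquad\text{and}\qquad M'|\omega_1=M|\omega_1.$$
Every element of $M'$ has the form $i(f)(a)$ with $a\in[\omega_1]^{<\omega}$. So $M'=\Ult(M,F)$, where $F$ is the $(\xi,\omega_1)$-extender derived from $i$. By \eqref{equation:Trace}, we have $i(b)=B_\gamma$ whenever $b\in M$, $\gamma<\xi$ and $b=B_\gamma\cap\xi$. Thus $F$ can be computed from $M$, $\xi$ and $\vec{B}$, and therefore $F\in H$.

Composing $\pi^{-1}$ with the isomorphism from $M_D$ to $M^+$ gives an elementary embedding $\tau:M'\to M^+$. It agrees with $h^+:M\to M^+$ on $M|\omega_1$. The pair $\langle h^+,\tau\rangle$ therefore copies normal trees on the phalanx $\langle M,M',\omega_1\rangle$ to normal trees on the mouse $M^+$. So this phalanx is iterable, and by Fact \ref{fact:Mice}\eqref{item:Absolute} it is iterable in $H$. Applying Fact \ref{fact:Maximal} in $H$, we obtain $F\uhr\nu\in M$ for all $\nu<\omega_1$. By acceptability, these extenders belong to $M|\omega_1=K|\omega_1$.

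Since $M$ and $M'$ have the same subsets of $\xi$, the ordinal $\xi$ is inaccessible in $M$. Hence $\omega_1$ is inaccessible in $M'$, and so in $K$. Given $f:\xi\to\xi$ in $K$, we have $i(f)(\xi)<\omega_1$. Choose a $K$-cardinal $\nu$ with $\xi<\nu<\omega_1$ and $V^K_{i(f)(\xi)}\in K|\nu$. Then $F\uhr\nu$ witnesses the Shelah property of $\xi$ for $f$ in $K$. So $\xi$ is a Shelah cardinal in $K$, and in particular a Woodin cardinal there. This contradicts our standing assumption.
\end{proof}

\begin{corollary}\label{corollary:Short}
$\mo<\omega_2$.
\end{corollary}

\begin{proof}
Let $M$ be given by Theorem \ref{theorem:Bound}. Write it as the union of a continuous chain of countable elementary substructures, with collapses $M_\xi$ for $\xi<\omega_1$. Given a countable mouse $N$, collapse a countable $X\prec\HH{\omega_2}$ that contains this chain and the coiteration of $N$ and $M$. This shows that $N\leq^*M_{X\cap\omega_1}$. It therefore suffices to show that each countable mouse $P$ has rank less than $\omega_2$ among the countable mice.

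Consider the countable premice that satisfy the first-order conditions of Definition \ref{definition:Mouse} and embed elementarily into a proper initial segment of a countable normal iterate of $P$. They are all mice, and they include every countable mouse $N<^*P$. By Fact \ref{fact:Mice}\eqref{item:Unique}, both the set of their codes and the restriction of $<^*$ to this set are $\mathbf{\Sigma}^1_2$. By the Kunen--Martin Theorem, a well-founded $\mathbf{\Sigma}^1_2$-relation has rank less than $\omega_2$.
\end{proof}

\section{The length of the mouse order}\label{section:Length}

The following result is essentially contained in Steel's proof of the $\Sigma^1_3$-correctness of $K$ \cite[Theorem 7.9]{CMIP}. We include a proof of the version we need. The idea of iterating a small hull is Steel's, while Lemma \ref{lemma:Sharp} is derived from Section \ref{section:Doubles}.

\begin{theorem}\label{theorem:Long}
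If $x$ is a real and $x^\dagger$ exists, then $(\omega_1^V)^{+L[x]}\leq\mo$.
\end{theorem}

\begin{lemma}\label{lemma:Sharp}
Let $a$ be a set of ordinals such that $a^\#$ exists, and let $\lambda>\sup(a)$ be a singular cardinal. Then there is no mouse $N\in L[a]$ with $K|\lambda^+<^*N$.
\end{lemma}

\begin{proof}
By Fact \ref{fact:Covering}, $M=K|\lambda^+$ is a mouse that contains pairwise distinct sets $b_\xi\subseteq\lambda$ for $\lambda\leq\xi<\lambda^+$. Suppose that $M<^*N\in L[a]$. By Lemma \ref{lemma:Base} and Theorem \ref{theorem:Double}, the hypothesis of Lemma \ref{lemma:Ineffable} holds for $\kappa=\lambda^+$, $p=\langle N,a,a^\#,\lambda\rangle$ and any large regular $\chi$. Its conclusion shows that stationarily many $b_\xi$ are equal, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:Long}]
Set $\mu=\omega_1^V$. Since $x^\dagger$ exists, there is an inner model of $\mathrm{ZFC}$ that contains $x$ and in which $\mu$ carries a normal measure $U$. We work in this model. Let $\mo_\mu$ be the order type of its mouse order on the mice of cardinality less than $\mu$. By Fact \ref{fact:Mice}, these are countable mice in the original universe, and they are ordered in the same way there. So it suffices to show that $\mo_\mu\geq\mu^{+L[x]}$.

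Suppose not. Then there are a Skolem term $t$ and $x$-indiscernibles $\vec{\eta}$ below $\mu$ such that $\mo_\mu=t^{L[x]}(x,\vec{\eta},\mu,\vec{\iota}\,)$ for every increasing tuple $\vec{\iota}$ of $x$-indiscernibles above $\mu$ of the right length. Let $V_\Theta$ be sufficiently elementary. Take $Y\prec V_\Theta$ of cardinality less than $\mu$ that contains $x$, $U$ and all ordinals up to and including those in $\vec{\eta}$. Let $H_0$ be its collapse, and let $H_\mu$ be the $\mu$-th iterate of $H_0$ by the image of $U$.

The iteration sends the collapse of $\mu$ to $\mu$, and it fixes $x^\#$ and $\vec{\eta}$. Hence $H_\mu$ computes the same value for $\mo_\mu$. Moreover, $H_\mu$ embeds elementarily into the image of $V_\Theta$ in the $\mu$-th iterate of the universe by $U$. By Fact \ref{fact:Mice}, the mice of $H_\mu$ are therefore mice, and $H_\mu$ orders them correctly. Those of cardinality less than $\mu$ thus give a subset of order type $\mo_\mu$ in a well-order of type $\mo_\mu$. Such a subset is cofinal.

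Now $H_\mu\in L[a]$ for a bounded subset $a$ of $\mu$ that codes $H_0$, and $a^\#$ exists because $\mu$ is measurable. Pick a singular cardinal $\lambda$ with $\sup(a)<\lambda<\mu$. By cofinality, some mouse $N\in H_\mu$ satisfies
$$K|\lambda^+<^*K|(\lambda^{++})^K\leq^*N.$$
This contradicts Lemma \ref{lemma:Sharp}.
\end{proof}

\section{Consistency strength results}\label{section:Strength}

We now drop our standing assumption. To obtain the daggers required by Theorem \ref{theorem:Long}, we use the theorem of Steel and Welch, relativized to a real in the usual way.

\begin{fact}[\cite{SW}]\label{fact:SW}
If every real has a sharp and $u_2=\omega_2$, then every real $x$ belongs to an inner model with a strong cardinal. In particular, $x^\dagger$ exists.
\end{fact}

\begin{proof}[Proof of Theorem \ref{theorem:Main}]
Suppose that there is no inner model with a Woodin cardinal. Fact \ref{fact:SW} and Theorem \ref{theorem:Long} give $u_2\leq\mo$, and Corollary \ref{corollary:Short} gives $\mo<\omega_2$. This is a contradiction.

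Now suppose only that some real $z$ belongs to no inner model with a Woodin cardinal. The same argument applies to premice built over $z$ and the core model $K(z)$, provided that the sets $x$ and $a$ above are chosen to code $z$.
\end{proof}

\subsection{Closed unbounded sets}

We return to the principles from the introduction. Both statements below hold if the non-stationary ideal on $\omega_1$ is saturated and there is a measurable cardinal.

\begin{theorem}\label{theorem:Clubs}
Each of the following statements implies that there is an inner model with a Woodin cardinal.
\begin{enumerate}
\item\label{item:ACG} Admissible club guessing holds.
\item\label{item:Sigma} There is a measurable cardinal, there is a normal precipitous ideal on $\omega_1$, and every $\mathbf{\Sigma}_1$-stationary subset of $\omega_1$ is stationary.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem \ref{theorem:Main}, it suffices to show that \eqref{item:Sigma} implies \eqref{item:ACG} and that \eqref{item:ACG} implies $u_2=\omega_2$. These arguments follow \cite{LSS} and \cite{W}, respectively.

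Assume \eqref{item:Sigma}. Then every real has a sharp, and every closed unbounded subset of $\omega_1$ contains a closed unbounded $C$ such that $\{C\}$ is $\Sigma_1$-definable from $\omega_1$ and some $z\in\HH{\omega_1}$. Let $N$ be the collapse of a countable elementary submodel of a large $V_\Theta$ that contains $z$, $C$, the ideal and the measurable cardinal. Let $\bar{C}$ be the image of $C$. Then $N$ is generically iterable (see \cite[\S1]{Larson}). By $\Sigma_1$-upwards absoluteness, every generic iteration of $N$ of length $\omega_1$ sends $\bar{C}$ to $C$. Hence $\alpha\in C$ if and only if some countable generic iteration sends $\bar{C}$ to a set containing $\alpha$. This is $\Sigma^1_2$ in codes for $\alpha$ and $N$. By Shoenfield absoluteness, $C$ is constructible from any real coding $N$.

Assume \eqref{item:ACG}, and let $s:\omega_1\to\alpha$ be a surjection onto an ordinal. Let $f(\xi)$ be the order type of $s[\xi]$. Pick a real $x$ and a closed unbounded $C\in L[x]$ consisting of closure points of $f$. Let $\pi$ collapse a countable $X\prec\HH{\omega_2}$ that contains $s$, $x$ and $C$, and set $\xi=X\cap\omega_1$. Then $C$ contains all countable $x$-indiscernibles above $\xi$, so
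$$\pi(\alpha)=f(\xi)<\min(C\setminus(\xi+1))<\xi^{+L[x^\#]}=\pi\bigl((\omega_1^V)^{+L[x^\#]}\bigr).$$
The last equality holds because $x^{\#\#}\in X$. Hence $\alpha<u_2$.
\end{proof}

\subsection{Determinacy}

With more sharps, Theorem \ref{theorem:Main} has a consequence that does not mention inner models.

\begin{corollary}\label{corollary:Determinacy}
Assume that $\boldsymbol{\delta}^1_2=\omega_2$, and that either every set has a sharp or there is a measurable cardinal. Then all $\mathbf{\Delta}^1_2$ games are determined.
\end{corollary}

\begin{proof}
If $\mu$ is measurable, then we can work in $V_\mu$. So assume that every set has a sharp, and fix a $\Delta^1_2(z)$ game. By Theorem \ref{theorem:Main}, there is a set of ordinals $a$ such that $L[a]$ contains $z$ and has a Woodin cardinal $\delta$. By collapsing a countable elementary submodel that contains $a^\#$, we may assume that $\sup(a)$ and $\delta$ are countable. Then $V$ contains a filter $G$ that is $\col(\omega,\delta)$-generic over $L[a]$.

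Woodin showed that collapsing a Woodin cardinal in this way forces the determinacy of all games that are $\Delta^1_2$ in a real of the ground model (see \cite[\S6]{Neeman}). By Shoenfield absoluteness, the two definitions of our game agree in $L[a][G]$, so one of the players has a winning strategy there. The statement that this strategy is winning is $\Pi^1_2$, and hence it also holds in $V$.
\end{proof}

\section{Open Problems}\label{section:Problems}

Our results place $u_2=\omega_2$ and admissible club guessing between a Woodin cardinal and a Woodin cardinal with a measurable cardinal above it. They do not give an exact equiconsistency. The inner model obtained in Theorem \ref{theorem:Main} is not known to have a sharp, which is the reason for the additional hypothesis of Corollary \ref{corollary:Determinacy}.

\begin{question}
If every real has a sharp and $u_2=\omega_2$, are all $\mathbf{\Delta}^1_2$ games determined?
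\end{question}

Sections \ref{section:Doubles} and \ref{section:Bound} do not use the theorem of Steel and Welch. It is needed only because Theorem \ref{theorem:Long} assumes a dagger. The next question is closely related to the problem whether sharps for reals suffice for the $\Sigma^1_3$-correctness of $K$.

\begin{question}
Assume that every real has a sharp and that there is no inner model with a Woodin cardinal. Does $\mo=u_2$ hold?
\end{question}

\end{document}
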